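\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dive}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}

\title[Storage capacity of two-layer threshold networks]{The storage capacity of two-layer threshold networks by the Rice method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rice method; Storage capacity; Committee machine; Anti-concentration; Noise sensitivity}
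\subjclass[2020]{60D05; 60G15; 68T07; 82C32}

\begin{document}

\begin{abstract}
How many Gaussian points of $\R^n$, carrying random labels, can be fitted by a network with one hidden layer of $K$ threshold units? The bounds known since the late 1980s leave a gap between $nK$ and $nK\log K$. For the fully connected committee machine, the replica method predicts the order $nK\sqrt{\log K}$.

We prove that the answer is $(\frac12+o(1))\,nK\log_2K$, when $n$ and then $K$ go to infinity. This holds for committee machines and for networks with arbitrary thresholds and output weights. In particular, the replica prediction is false. The upper bound rests on an anti-concentration inequality for sums of correlated signs, which we obtain from a Rice formula on a hyperplane arrangement.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Storage capacity}
A basic measure of the size of a family of classifiers is the number of random examples that it can fit exactly. Let $x_1,\dots,x_P$ be independent standard Gaussian vectors of $\R^n$, called patterns. Let $y_1,\dots,y_P$ be uniform signs, independent of each other and of the patterns. A single half-space fits about $2n$ such examples \cite{Cover}. The next case is that of one hidden layer. We set $\sgn u=1$ if $u>0$ and $\sgn u=-1$ otherwise.

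\begin{definition}[Networks and committee machines]
A network with $K$ units is a function
\[
F(x)=\sgn\Big(a_0+\sum_{k=1}^Ka_k\sgn\big(\ip{w_k}{x}-\theta_k\big)\Big),\qquad w_k\in\R^n,\quad a_k,\theta_k\in\R .
\]
It is a (fully connected) committee machine if $K$ is odd, $a_0=0$, and $a_k=1$, $\theta_k=0$ for all $k\geq1$. It stores the sample if $F(x_\mu)=y_\mu$ for all $\mu\leq P$.
\end{definition}

\noindent
Put $P=\lfloor\alpha nK\rfloor$, so that $\alpha$ is the number of patterns per weight. The storage capacity is the largest $\alpha$ for which the sample can be stored with high probability as $n\to\infty$. Counting the cells of an arrangement gives the following bound.

\begin{theorem}[\cite{MD}]\label{thm:MD}
Let $\eps>0$, let $K$ be large enough and let $\alpha\geq(1+\eps)\log_2K$. The probability that some committee machine with $K$ units stores the sample tends to zero as $n\to\infty$.
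\end{theorem}

\noindent
The known constructions give $\alpha$ of order one. As far as we know, it had not been proved that the capacity is unbounded in $K$, and the leading term of Theorem~\ref{thm:MD} had not been improved.

\subsection{Contribution}
We determine the growth of the capacity and its leading constant.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2)$ there is $K_0$ such that the following holds for all $K\geq K_0$, with $P=\lfloor\alpha nK\rfloor$ and $n\to\infty$.
\begin{enumerate}
\item[$\mathrm{(a)}$] If $\alpha\geq(\frac12+\eps)\log_2K$, the probability that some network with $K$ units stores the sample tends exponentially to zero.
\item[$\mathrm{(b)}$] If $\alpha\leq(\frac12-\eps)\log_2K$ and $K$ is odd, the probability that some committee machine with $K$ units stores the sample tends to one.
\end{enumerate}
\end{theorem}

\begin{remark}
Thresholds and real output weights therefore bring nothing at leading order. The theorem says nothing about small $K$, and part (b) does not provide an efficient algorithm.
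\end{remark}

\begin{example}\label{ex:pair}
For a small $\rho>0$, two almost opposite units cancel outside a thin wedge. Off their two hyperplanes,
\begin{equation}\label{eq:wedge}
\sgn\ip{w+\rho v}{x}+\sgn\ip{-w+\rho v}{x}=2\sgn\ip vx\,\one\{|\ip wx|<\rho|\ip vx|\}.
\end{equation}
When $\rho\approx1/K$, there are about $K^n$ essentially different choices of $w$. Two units then carry $n\log_2K$ bits, which explains the factor $1/2$. Part (b) shows that all these bits can be used, and part (a) that no other design does better.
\end{example}

\subsection{Earlier approaches to the capacity}
We review them according to the method used.

\subsubsection{Explicit constructions}
Baum \cite{Baum} encloses $n$ patterns at a time in an infinitely thin slab bounded by two units. This stores any sample in general position with $P$ of order $nK$; see also \cite{Kow}. The use of pairs of units is his, and our last step is his construction. For specially placed points, the order $nK\log K$ is known from lower bounds on the Vapnik--Chervonenkis dimension \cite{Sak}. These bounds do not apply to a random sample.

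\subsubsection{The replica method}
The study of committee machines in statistical physics goes back to \cite{BHS,EKTVZ}. Monasson and Zecchina \cite{MZ} introduced a computation based on internal representations for the tree machine, whose units read disjoint blocks of coordinates. It was extended to the fully connected machine by Urbanczik \cite{Urb} and by Xiong, Kwon and Oh \cite{XKO}. The outcome is a capacity of order $\sqrt{\log K}$; see the book \cite{EVdB}. These computations are not rigorous, and Theorem~\ref{thm:main}(b) disproves their conclusion for the fully connected machine.

\subsubsection{Gaussian comparison}
Stojnic \cite{Sto} has derived upper bounds for the tree machine from Gaussian comparison inequalities. That architecture excludes the pairs of Example~\ref{ex:pair}, and we do not study it.

\subsection{Outline of the paper}
Section~\ref{sec:rice} states our anti-concentration inequality, which is proved in Section~\ref{sec:proof}. Sections~\ref{sec:upper} and~\ref{sec:lower} prove parts (a) and (b) of Theorem~\ref{thm:main}. Three auxiliary lemmas are in the appendices. Throughout, $\varphi$ is the standard Gaussian density, $\|\cdot\|$ is the operator norm, and $C$ denotes constants that depend only on $\eps$.

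\section{Rice method bound for sums of correlated signs}\label{sec:rice}

The Rice method \cite{AW} computes the mean number of crossings, or of critical points, of a smooth random process. Aza\"is, De Castro and Mourareau \cite{ADM} showed how to use it for a process whose singularities lie on a hyperplane arrangement. They cut the domain along the arrangement and write one formula on each stratum, where some of the Gaussian linear forms vanish. In this way they count local maxima and prove the Null-Space Property.

Our setting is similar, but we consider the input of the output unit of a network, and we count level crossings instead of maxima. This function is constant on the cells of an arrangement, so all its crossings take place on the walls. We build a motion along which the up-crossings are much more numerous than the down-crossings. Their difference is small by the divergence theorem, so there are few crossings of either kind.

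\subsection{An explicit inequality}
Let $e_1,\dots,e_K$ be unit vectors of $\R^d$ with Gram matrix $R$, and let $g$ be a standard Gaussian vector of $\R^d$. Given real numbers $a_k,m_k$ and $t>0$, set
\[
h(g)=\sum_ka_k\one\{\ip{e_k}{g}>m_k\},\qquad N(t)=\sum_k\min\Big(1,\frac{a_k^2}{t^2}\Big)\varphi(m_k).
\]

\begin{theorem}[Anti-concentration and stability]\label{thm:rice}
Assume that $\|R\|\leq2-\eps$, and let $u\in\R$.
\begin{enumerate}
\item[$\mathrm{(a)}$] If $N(t)\geq\max(1,m_1^2,\dots,m_K^2)$, then
\[
\P\{|h(g)-u|\leq t\}\leq C\,N(t)^{-1/6}.
\]
\item[$\mathrm{(b)}$] Let $\eta\in(0,1)$ and $g'=g\cos\eta+g''\sin\eta$, where $g''$ is an independent copy of $g$. If $\max_k|m_k|\leq\eta^{-1/4}$, then
\[
\P\big\{\sgn(h(g)-u)\neq\sgn(h(g')-u)\big\}\leq C\eta^{1/12}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For $R=\Id$, better exponents follow from the Kolmogorov--Rogozin inequality \cite{Rog} and from Peres' theorem on weighted majorities \cite{Per}. The point here is that $R$ may be singular, and that the constant $2$ is optimal. Indeed, $h(g)=\sum_{j\leq K/2}\one\{-1/K<g_j\leq1/K\}$ has $\|R\|=2$ and $N(1)$ of order $K$, yet it vanishes with probability bounded away from zero. This constant $2$ produces the factor $1/2$ of Theorem~\ref{thm:main}(a).
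\end{remark}

\section{Proof of Theorem \ref{thm:rice}}\label{sec:proof}

\subsection{Model and notation}
We discard the terms with $a_k=0$. Changing the signs of $a_k$, $e_k$ and $m_k$ together adds a constant to $h$ almost surely, so we may assume that $a_k>0$. Write
\[
z_k=\ip{e_k}{g},\qquad p_k=\varphi(m_k),\qquad b_k=\min(1,a_k/t),\qquad N=N(t)=\sum_kb_k^2p_k .
\]
The assumption on $R$ gives $|R_{kl}|\leq1-\eps$ for $k\neq l$, and
\begin{equation}\label{eq:R}
\sum_kR_{kl}^2\leq2\quad\text{for all }l,\qquad\text{hence}\qquad\sum_{k,l}R_{kl}^2\,b_kb_l\sqrt{p_kp_l}\leq2N .
\end{equation}
Set $\sigma=N^{-1/2}$. Under the assumption of part (a), we have $\sigma\leq1$ and $\sigma|m_k|\leq1$. Therefore
\begin{equation}\label{eq:flat}
e^{-2}p_k\leq\varphi(z)\leq e^2p_k\qquad\text{whenever }|z-m_k|\leq\sigma .
\end{equation}
Finally, $\varphi_r$ is the density of a pair of standard Gaussian variables with correlation $r$.

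\subsection{Cutting the space along the walls}
The walls $H_l=\{z_l=m_l\}$ are pairwise distinct, and $h$ is constant on each cell that they cut out. Denote by $\P_l$, $\E_l$ and $\Var_l$ the law, mean and variance conditionally on $z_l=m_l$. Let $h_l$ be the sum $h$ without its $l$-th term. For a function $\chi:\R\to\R$, the jump of $\chi(h)$ across $H_l$ is
\[
\Delta_l=\chi(h_l+a_l)-\chi(h_l).
\]
The right-hand side of the next formula is the rate of up-crossings minus the rate of down-crossings when $g$ moves with velocity $V(g)$, each crossing being weighted by its jump.

\begin{lemma}[Rice formula on the walls]\label{lem:rice}
Let $V$ be a smooth vector field, bounded together with its derivative, and let $\delta V=\ip gV-\dive V$. Then
\[
\E[\chi(h)\,\delta V]=\sum_lp_l\,\E_l\big[\Delta_l\ip{V}{e_l}\big].
\]
\end{lemma}

\begin{proof}
If $\gamma$ is the density of $g$, then $\gamma\,\delta V=-\dive(\gamma V)$. Apply the divergence theorem on each cell and multiply by the value of $\chi(h)$ there. Almost every point of $H_l$ borders exactly two cells, with inner normals $\pm e_l$. Their contributions add up to $\Delta_l\ip V{e_l}\gamma$. The measure with density $\gamma$ on $H_l$ is $p_l\P_l$.
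\end{proof}

\subsection{Probability on the walls}
We first prove that
\begin{equation}\label{eq:walls}
\sum_lb_l^2p_l\,\P_l\{|h_l-u|\leq2t\}\leq CN^{3/4}.
\end{equation}
Take $\chi(x)=\max(-3,\min(3,(x-u)/t))$. Then $0\leq\Delta_l\leq6b_l$, and $\Delta_l\geq b_l$ when $|h_l-u|\leq2t$. Fix a smooth function $\psi$ supported in $[-1,1]$, with $\psi(0)=1$ and $\int\psi=0$. Set
\[
\psi_k(z)=\psi\Big(\frac{z-m_k}{\sigma}\Big)\frac{p_k}{\varphi(z)},\qquad V=\sum_kb_k\psi_k(z_k)\,e_k .
\]
We have $\psi_k(m_k)=1$, $\E\psi_k(z_k)=0$ and, by \eqref{eq:flat}, $|\psi_k|\leq C$. On the wall $H_l$,
\[
\ip V{e_l}=b_l+S_l,\qquad S_l=\sum_{k\neq l}R_{kl}b_k\psi_k(z_k).
\]
By Lemma~\ref{lem:rice}, the left-hand side of \eqref{eq:walls} is at most
\begin{equation}\label{eq:three}
3\,\E|\delta V|+6\sum_lb_lp_l|\E_lS_l|+6\sum_lb_lp_l\sqrt{\Var_lS_l}.
\end{equation}
We bound the three terms in turn.

First, $\delta V=-\sigma^{-1}\sum_kb_k\psi'((z_k-m_k)/\sigma)\,p_k/\varphi(z_k)$. The $k$-th term is centered and has second moment at most $Cb_k^2p_k/\sigma$. Lemma~\ref{lem:gauss}(a) gives $\E|\delta V|\leq C\sqrt{N/\sigma}$.

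Second, for $k\neq l$, Lemma~\ref{lem:gauss}(b) and \eqref{eq:flat} give
\[
p_l|\E_l\psi_k(z_k)|=\Big|\int\psi_k(z)\big(\varphi_{R_{kl}}(z,m_l)-\varphi(z)p_l\big)\,dz\Big|\leq C\sigma|R_{kl}|\sqrt{p_kp_l}.
\]
By \eqref{eq:R}, the second term of \eqref{eq:three} is at most $C\sigma N$.

Third, under $\P_l$ the variables $(z_k)_{k\neq l}$ have variances at least $\eps$ and a covariance matrix of norm at most $2$. Their correlation matrix has norm at most $2/\eps$. Since $\varphi_{R_{kl}}(z,m_l)\leq C\varphi(z)$, Lemma~\ref{lem:gauss}(a) yields
\[
p_l\Var_lS_l\leq C\sum_{k\neq l}R_{kl}^2b_k^2\int\psi_k(z)^2\varphi_{R_{kl}}(z,m_l)\,dz\leq C\sigma\sum_kR_{kl}^2b_k^2p_k .
\]
The sum of these bounds over $l$ is at most $C\sigma N$. By the Cauchy--Schwarz inequality, the third term of \eqref{eq:three} is at most $C\sqrt\sigma N$. As $\sigma=N^{-1/2}$, this proves \eqref{eq:walls}.

\subsection{From the walls to the whole space}
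Let $s=N^{-2/3}\leq\sigma$, and define
\[
E=\{|h-u|\leq t\},\qquad I_l=\{m_l-s<z_l\leq m_l\},\qquad Y=\sum_lb_l^2\one_{I_l}.
\]
By \eqref{eq:flat} and Lemma~\ref{lem:gauss}(a), we have $\E Y\geq e^{-2}sN$ and $\Var Y\leq CsN$. Hence
\begin{equation}\label{eq:Y}
e^{-2}sN\,\P(E)\leq\E[Y\one_E]+C\sqrt{sN}.
\end{equation}
Let $g^l$ be the orthogonal projection of $g$ onto $H_l$. It is independent of $z_l$ and has law $\P_l$. On $I_l$ we have $h(g)=h_l(g)$, and the move from $g$ to $g^l$ changes $z_k$ by at most $s|R_{kl}|$. If the walls crossed by this move have total weight $\sum b_k<1$, then $h_l$ changes by less than $t$. So, on $I_l$,
\[
\one_E\leq\one\{|h_l(g^l)-u|\leq2t\}+\sum_{k\neq l}b_k\one\{|z_k-m_k|\leq s|R_{kl}|\}.
\]
By Lemma~\ref{lem:gauss}(b) and \eqref{eq:flat},
\[
\P\big(I_l\cap\{|z_k-m_k|\leq s|R_{kl}|\}\big)\leq Cs^2\big(|R_{kl}|p_kp_l+R_{kl}^2\sqrt{p_kp_l}\big).
\]
Moreover $\sum_k|R_{kl}|b_kp_k\leq\sqrt{2N}$. Together with \eqref{eq:R} and \eqref{eq:walls}, these bounds give
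\[
\E[Y\one_E]\leq CsN^{3/4}+Cs^2N^{3/2}.
\]
We deduce from \eqref{eq:Y} that $\P(E)\leq C\big(N^{-1/4}+s\sqrt N+(sN)^{-1/2}\big)\leq CN^{-1/6}$, which is part (a).

\subsection{Crossings along a rotation}
We turn to part (b). The process $\vartheta\mapsto\ip{e_k}{g\cos\vartheta+g''\sin\vartheta}$ is stationary. By the classical Rice formula, its mean number of crossings of the level $m_k$ on $[0,\eta]$ is $\eta\sqrt{2/\pi}\,p_k$. Hence the $k$-th indicator takes different values at $g$ and $g'$ with probability at most $\eta p_k$. This is enough if $\sum_kp_k\leq\eta^{-1/2}$.

Otherwise, choose $t$ with $N(t)=\eta^{-1/2}$, which is possible by continuity. For the terms with $a_k>t$ we use a union bound. For the others we use Chebyshev's inequality and Lemma~\ref{lem:gauss}(a), applied to the pairs $(\ip{e_k}g,\ip{e_k}{g''})$. We obtain
\[
\P\{|h(g)-h(g')|>t\}\leq2\eta N(t)=2\sqrt\eta .
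\]
Outside this event, a change of sign of $h-u$ forces $|h(g)-u|\leq t$. Part (a) concludes the proof.\qed

\section{Upper bound on the capacity}\label{sec:upper}

\subsection{Every network tolerates a large perturbation}
The units of an arbitrary network need not satisfy $\|R\|<2$. We enforce this condition by a rescaling, which is a truncated form of the radial isotropic position of Barthe \cite{Bar} and Forster \cite{For}.

\begin{lemma}\label{lem:perturb}
Let $K$ be large and let $F$ be a network with $K$ units on $\R^K$. There is a symmetric matrix $A$, with eigenvalues in $[0,1)$, such that
\[
-\tfrac12\log\det(\Id-A^2)\leq(\tfrac12+\eps)K\log K+CK\log\log K
\]
and, for independent standard Gaussian vectors $x,\zeta$ of $\R^K$,
\[
\P\big\{F(x)\neq F\big(Ax+(\Id-A^2)^{1/2}\zeta\big)\big\}\leq C(\log K)^{-1/3}.
\]
\end{lemma}

\begin{proof}
Constant units can be absorbed in $a_0$, so we may assume that $|w_k|=1$. Let $\Lambda=(K\log K)^2$, and choose $(d_k)\in[1,\Lambda]^K$ minimizing
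\[
\log\det\Big(\Id+\sum_kd_kw_kw_k^\top\Big)-(\tfrac12+\eps)\sum_k\log d_k .
\]
Set $\Gamma=(\Id+\sum_kd_kw_kw_k^\top)^{-1}$ and $\tau_k=d_k|\Gamma^{1/2}w_k|^2$. At the point $(1,\dots,1)$ the objective is at most $K\log2$, by the inequality of arithmetic and geometric means. Therefore
\begin{equation}\label{eq:det}
-\log\det\Gamma\leq K\log2+(\tfrac12+\eps)K\log\Lambda .
\end{equation}
The derivative of the objective in $\log d_k$ is $\tau_k-\frac12-\eps$. Thus $\tau_k\geq\frac12+\eps$ whenever $d_k<\Lambda$. Put $e_k=\Gamma^{1/2}w_k/|\Gamma^{1/2}w_k|$. Since $\sum_k\tau_ke_ke_k^\top=\Id-\Gamma$, we have $\tau_k\leq1$ for all $k$, and
\begin{equation}\label{eq:frame}
\Big\|\sum_{k:\,d_k<\Lambda}e_ke_k^\top\Big\|\leq\frac1{\frac12+\eps}\leq2-\eps .
\end{equation}

Let $\eta=(\log K)^{-4}$, let $g,g'$ be as in Theorem~\ref{thm:rice}(b), and let $x^0\sim\mathcal N(0,\Id-\Gamma)$ be independent of them. The vectors
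\[
x=x^0+\Gamma^{1/2}g,\qquad x'=x^0+\Gamma^{1/2}g'
\]
are standard Gaussian, with cross-covariance $A=\Id-(1-\cos\eta)\Gamma$. Hence $(x,x')$ has the law of the pair in the statement. Moreover $\Id-A^2\succeq\Id-A\succeq\eta^2\Gamma/4$, so the first claim follows from \eqref{eq:det}.

Given $x^0$, the value of unit $k$ at $x$ is $\sgn(\ip{e_k}g-m_k)$, where
\[
m_k=(\theta_k-\ip{w_k}{x^0})/|\Gamma^{1/2}w_k| .
\]
Freeze at its value at $x^0$ every unit such that $d_k=\Lambda$ or $|m_k|>\log K$. If $d_k=\Lambda$, then $\ip{w_k}{x-x^0}$ has variance at most $1/\Lambda$ and $\ip{w_k}{x^0}$ has variance at least $1/2$. The frozen value is then wrong with probability at most $C\Lambda^{-1/2}$. If $|m_k|>\log K$, it is wrong with conditional probability at most $e^{-(\log K)^2/2}$. So freezing changes $F(x)$ or $F(x')$ with probability at most $C/\log K$.

By \eqref{eq:frame}, Theorem~\ref{thm:rice}(b) applies to the remaining units, conditionally on $x^0$. It bounds the probability of a change of output by $C\eta^{1/12}=C(\log K)^{-1/3}$.
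\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a)}
We show that a solution is surrounded by a large volume of approximate solutions, and we compare this volume with its mean. This comparison is the PAC-Bayesian argument of \cite{McA}.

By monotonicity we may take $\alpha=(\frac12+\eps)\log_2K$. Choose $\beta$ large, then $\delta'$ small, then $\delta$ small with $1/\delta$ an integer, such that
\[
e^{-\beta}+2\beta\delta'\leq\tfrac\eps4\log2,\qquad\delta'\log\frac1{3\delta}\geq5 .
\]
These numbers depend only on $\eps$. We then take $K$ large, and finally $n$ large.

Let $\Xi$ be a $K\times n$ matrix of independent $\mathcal N(0,1/n)$ entries, independent of the sample. Call \emph{mass} of a subset of $\R^{n+K}$ the probability that it contains $(x_1,\Xi x_1)$. Let $\mathcal C$ be the class of the sets on which two networks with $K$ units on $\R^{n+K}$ disagree. By Sauer's lemma for half-spaces, $\mathcal C$ has at most
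\[
2^{2^{K+1}}\Big(\frac{2eP}{\delta(n+K+1)}\Big)^{2K(n+K+1)}\leq e^{3P}
\]
traces on $2P/\delta$ points. Here we used $P\geq0.72\,nK\log K$.

Apply Lemma~\ref{lem:rare} to the points $(x_\mu,\Xi_\mu x_\mu)$, where the $\Xi_\mu$ are independent copies of $\Xi$. With probability at least $1-2e^{-P}$, no set of $\mathcal C$ of mass at most $\delta$ contains $\delta'P$ of these points. We average over the $\Xi_\mu$ and use Markov's inequality. With probability at least $1-2e^{-P}/\delta'$, the patterns satisfy
\begin{equation}\label{eq:rare}
\sum_\mu\P_\Xi\{(x_\mu,\Xi x_\mu)\in B\}\leq2\delta'P\qquad\text{for all }B\in\mathcal C\text{ of mass at most }\delta .
\end{equation}

Half-spaces of $\R^K$ form a totally bounded family for the Gaussian measure. So there is a finite set $\mathcal F$ of networks with $K$ units on $\R^K$, independent of $n$, such that every such network agrees with a member of $\mathcal F$ outside a set of Gaussian measure $\delta/4$. For $F_0\in\mathcal F$ and a $K\times n$ matrix $U'$, let $\mathrm{err}(F_0,U')$ be the number of $\mu$ such that $F_0(U'x_\mu)\neq y_\mu$. It is binomial with parameters $P$ and $1/2$. By Markov's inequality, with probability at least $1-|\mathcal F|e^{-n}$,
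\begin{equation}\label{eq:volume}
\log\E_\Xi\,e^{-\beta\,\mathrm{err}(F_0,\Xi)}\leq n-P(\log2-e^{-\beta})\qquad\text{for all }F_0\in\mathcal F .
\end{equation}

Assume that \eqref{eq:rare} and \eqref{eq:volume} hold and that some network stores the sample. Write it as $x\mapsto F(Ux)$, where $U$ has $K$ orthonormal rows and $F$ is a network on $\R^K$. Let $F_0\in\mathcal F$ approximate $F$, and let $A$ be given by Lemma~\ref{lem:perturb} with $\eps/2$ in place of $\eps$. The law of $(Ux_1,\Xi x_1)$ does not depend on $U$, and it tends in total variation to the standard Gaussian law on $\R^{2K}$. Hence the set
\[
B=\big\{(x,\zeta):F(Ux)\neq F_0\big(AUx+(\Id-A^2)^{1/2}\zeta\big)\big\}\in\mathcal C
\]
has mass at most $\delta$. By \eqref{eq:rare}, the random matrix $U'=AU+(\Id-A^2)^{1/2}\Xi$ satisfies $\E_\Xi\,\mathrm{err}(F_0,U')\leq2\delta'P$.

The relative entropy of the law of $U'$ with respect to that of $\Xi$ is
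\[
\tfrac n2\big(\operatorname{tr}A^2+\operatorname{tr}(\Id-A^2)-K-\log\det(\Id-A^2)\big)=-\tfrac n2\log\det(\Id-A^2).
\]
By Jensen's inequality, the left-hand side of \eqref{eq:volume} is therefore at least $-2\beta\delta'P+\frac n2\log\det(\Id-A^2)$. It follows that
\[
(1-\tfrac\eps4)P\log2\leq(\tfrac12+\tfrac\eps2)\,nK\log K+CnK\log\log K .
\]
The left-hand side is at least $(\frac12+\frac{3\eps}4)nK\log K-1$. This is a contradiction for large $K$.\qed

\section{Lower bound on the capacity}\label{sec:lower}

We prove Theorem~\ref{thm:main}(b) by a second moment computation on sums of wedges. It resembles the one used for sparse regression codes \cite{VJT}. It produces a machine with few errors, which we then repair.

\subsection{Model and notation}
We may take $\alpha=(\frac12-\eps)\log_2K$. Replacing $x_\mu$ by $y_\mu x_\mu$, we look for $K$ vectors such that each pattern has a positive inner product with more than half of them. Write
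\[
K=2J+2L+1,\qquad L=\lceil K/\log K\rceil .
\]
We use $J$ main pairs, $L$ pairs for the repair, and one arbitrary unit. Let $T=T(\eps)$ be the constant of Lemma~\ref{lem:majority}. All estimates below hold for $K$ large in terms of $\eps$, and $n$ large in terms of $K$.

Split a standard Gaussian vector as $x=(t,g)\in\R^J\times\R^{n-J}$. A \emph{frame} is an orthonormal family $W=(w_1,\dots,w_J)$ of $\R^{n-J}$. Given a frame, set
\[
z_j=\ip{w_j}g,\qquad\xi_j=\sgn(t_j)\,\one\{|z_j|<\rho|t_j|,\ |t_j|\leq\log J\},\qquad f=\one\Big\{\sum_j\xi_j\geq1\Big\}.
\]
The $\xi_j$ are independent, identically distributed and symmetric. We choose $\rho$ so that $\P\{\xi_j\neq0\}=T/J$; then $\rho\leq C/J$. The $j$-th main pair consists of the units $\sgn(\pm z_j+\rho t_j)$. By \eqref{eq:wedge}, its output is almost surely $2\xi_j$ when $|t_j|\leq\log J$.

Let $p=\E f$ and $\mathcal V(r)=\Var\E[f\,|\,\xi_1,\dots,\xi_r]$. Lemma~\ref{lem:majority} states that
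\begin{equation}\label{eq:V}
p\geq\tfrac13,\qquad1+\mathcal V(r)/p^2\leq2^{(1+\eps)r/J}\quad(0\leq r\leq J).
\end{equation}

\subsection{Correlation between two frames}
Set $\omega=J^{-1+\eps}$ and $\kappa=J^{-\eps/7}$. Consider a second frame $W'$, with its variables $z',\xi',f'$, and put $O_{jl}=\ip{w_j}{w'_l}$. Call $(j,l)$ \emph{close} if $O_{jl}^2>1-\omega^2$. The rows and columns of $O$ have norm at most one, so the close pairs form a matching. Let $r(W,W')$ be their number.

\begin{lemma}\label{lem:two}
For any two frames, $\Cov(f,f')\leq\mathcal V(r(W,W'))+\kappa$.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the sets of matched indices in the two frames. Put $f_S=\E[f\,|\,\xi_j,\,j\in S]$, and define $f'_{S'}$ likewise. We claim that, for every function $G$ with $|G|\leq1$,
\begin{equation}\label{eq:orth}
\big|\E[(f-f_S)\,G(\xi')]\big|\leq\kappa/2 .
\end{equation}
The same then holds with the frames exchanged. The lemma follows from the Cauchy--Schwarz inequality and the identity
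\[
\Cov(f,f')=\E[(f-f_S)f']+\E[(f_S-p)(f'-f'_{S'})]+\E[(f_S-p)(f'_{S'}-p)].
\]

To prove \eqref{eq:orth}, let $b=J^{-1+\eps/3}$. Treat the indices $j\notin S$ one after the other. If $|z_j|\leq b$, move $g$ along $w_j$ so as to replace $z_j$ by an independent Gaussian variable conditioned on $[-b,b]$. Each step preserves the law of $x$. Let $\tilde x$ be the final point.

Step $j$ can change $\xi'_l$ only if $|z_j|\leq b$ and $z'_l$ lies within $2b|O_{jl}|$ of $\pm\rho t_l$. The density of $(z_j,z'_l)$ is at most $(2\pi)^{-1}(1-O_{jl}^2)^{-1/2}$, so this has probability at most $3b^2|O_{jl}|(1-O_{jl}^2)^{-1/2}$. For each $j\notin S$, at most one $l$ has $O_{jl}^2>1/2$, and it satisfies $1-O_{jl}^2\geq\omega^2$. Hence
\begin{equation}\label{eq:cross}
\P\{\xi'(\tilde x)\neq\xi'(x)\}\leq3Jb^2\big(\omega^{-1}+\sqrt{2J}\big)\leq CJ^{-\eps/3}.
\end{equation}

For $j\notin S$, let $\mathcal G_j$ be generated by $t_j$ and $z_j\one\{|z_j|>b\}$. Let $\mathcal G$ be generated by these $\sigma$-fields, by $(t_j,z_j)_{j\in S}$, and by the component of $g$ orthogonal to $W$. The points $x$ and $\tilde x$ are independent given $\mathcal G$. Therefore
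\[
\big|\E[(f-f_S)(x)\,G(\xi'(\tilde x))]\big|\leq\big\|\E[f-f_S\,|\,\mathcal G]\big\|_2 .
\]
We have $\P\{\xi_j\neq0\,|\,\mathcal G_j\}\leq\pi_0:=2\rho\log J/b$. If $\phi$ is a function with $\phi(0)=0$, two applications of the Cauchy--Schwarz inequality give
\[
\Var\E[\phi(\xi_j)\,|\,\mathcal G_j]\leq\pi_0\,\E\phi(\xi_j)^2\leq\frac{\pi_0}{\P\{\xi_j=0\}}\Var\phi(\xi_j).
\]
So the maximal correlation between $\xi_j$ and $\mathcal G_j$ is at most $\sqrt{2\pi_0}$. For independent pairs, the maximal correlation between the two resulting vectors is the largest of the individual ones \cite{Wit}. Given $(t_j,z_j)_{j\in S}$, the variable $f-f_S$ is a centered function of $(\xi_j)_{j\notin S}$, bounded by one. Thus
\[
\big\|\E[f-f_S\,|\,\mathcal G]\big\|_2\leq\sqrt{2\pi_0}\leq CJ^{-\eps/6}\sqrt{\log J}.
\]
With \eqref{eq:cross}, this proves \eqref{eq:orth}.
\end{proof}

\subsection{A frame with a small deficit}
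Call the index $j$ \emph{irregular} for $x$ if $|t_j|>\log J$ or $\big||z_j|-\rho|t_j|\big|\leq J^{-2}$. This has probability at most $2J^{-2}$. Define the deficit of a pattern, and the least total cost, by
\[
D_W(x)=\Big(1-\sum_j\xi_j\Big)^++2\,\#\{j\text{ irregular}\},\qquad M=\min_W\sum_{\mu=1}^P\big(e^{D_W(x_\mu)}-1\big).
\]

\begin{lemma}\label{lem:deficit}
With probability tending to one, $M\leq nK/(\log K)^2$.
\end{lemma}

\begin{proof}
Let $Z$ be the Haar measure of the set of frames such that $D_W(x_\mu)=0$ for all $\mu$. Then $\E Z\geq(p-2/J)^P$. Since $D_W=0$ implies $f=1$, Lemma~\ref{lem:two} and \eqref{eq:V} give
\[
\frac{\E Z^2}{(\E Z)^2}\leq e^{10\kappa P}\,\E\,2^{(1+\eps)r(W,W')P/J},
\]
where $W$ and $W'$ are independent Haar frames.

If $w$ is uniform on the unit sphere of a space of dimension $d\geq2$ and $|w'|\leq1$, then $\P\{\ip w{w'}^2>1-\omega^2\}\leq\omega^{d-1}$. Indeed, the law $\mathrm{Beta}(\frac{d-1}2,\frac12)$ stochastically dominates $\mathrm{Beta}(\frac{d-1}2,1)$. Fix a matching and reveal the matched vectors of $W$ one at a time. A union bound over matchings gives
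\[
\P\{r(W,W')=r\}\leq\big(J^2\omega^{n-2J}\big)^r .
\]
On the other hand, $K/(2J)\to1$ and $(1+\eps)(1-2\eps)=1-\eps-2\eps^2$, so that $2^{(1+\eps)P/J}\leq\omega^{-n}J^{-\eps^2n}$. Summing a geometric series, we get $\E\,2^{(1+\eps)r(W,W')P/J}\leq2$ for large $n$. Hence
\begin{equation}\label{eq:second}
\P\{M=0\}\geq\P\{Z>0\}\geq\tfrac12e^{-10\kappa P}.
\end{equation}

Following an idea of Frieze \cite{Fri}, we combine \eqref{eq:second} with concentration. For a fixed frame, independence over $j$ gives
\[
\E e^{2D_W(x)}\leq e^2\big(1+e^6(T+2)/J\big)^J\leq v,
\]
where $v$ depends only on $\eps$. Let $M_\mu$ be the minimum computed without pattern $\mu$. A frame that attains $M_\mu$ can be chosen independently of $x_\mu$. Thus $M-M_\mu$ is nonnegative, and its second moment given the other patterns is at most $v$.

Put $Y_\mu=\E[M-M_\mu\,|\,x_1,\dots,x_\mu]$. The increments of the Doob martingale of $M$ are $Y_\mu-\E[Y_\mu\,|\,x_1,\dots,x_{\mu-1}]$. Hence $\Var M\leq vP$. Since $e^{-y}\leq1-y+y^2/2$ for $y\geq0$, we also have $\E e^{-\lambda(M-\E M)}\leq e^{\lambda^2vP/2}$ for all $\lambda\geq0$. It follows that
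\[
\P\{M=0\}\leq\exp\big(-(\E M)^2/(2vP)\big).
\]
By \eqref{eq:second}, $\E M\leq5\sqrt{v\kappa}\,P$. Chebyshev's inequality then gives $M\leq6\sqrt{v\kappa}\,P$ with probability tending to one. This suffices, because $\kappa$ is a negative power of $J$.
\end{proof}

\subsection{Repairing the errors}
Let $W$ attain $M$, write $D_\mu=D_W(x_\mu)$, and assume the bound of Lemma~\ref{lem:deficit}. Then
\begin{equation}\label{eq:total}
\sum_\mu D_\mu\leq(n-1)L,\qquad|\mathcal B|\leq Pe^{-\sqrt K},\quad\text{where }\mathcal B=\{\mu:D_\mu>\sqrt K\}.
\end{equation}

We first move the patterns of $\mathcal B$ out of all the wedges. We use the Euclidean form of the Null-Space Property, due to Kashin, Garnaev and Gluskin (see \cite{GG} and \cite[Chapters 9 and 10]{FR}). It states that, with probability tending to one, every $\gamma\in\R^P$ such that $\sum_\mu\gamma_\mu g_\mu=0$ satisfies
\[
\|\gamma\|_2\leq\lambda_0\|\gamma\|_1,\qquad\lambda_0=C\sqrt{\log(eP/n)/n}.
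\]
By duality, for every $c\in\R^P$ there is then $u\in\R^{n-J}$ such that $\max_\mu|\ip u{g_\mu}-c_\mu|\leq\lambda_0\|c\|_2$.

For each $j$, take $c_\mu=\sgn(z_{\mu j})(1+\rho|t_{\mu j}|)$ for $\mu\in\mathcal B$, and $c_\mu=0$ otherwise. With probability tending to one, $\sum_\mu(1+|t_{\mu j}|)^4\leq CP$ for all $j$. The Cauchy--Schwarz inequality and \eqref{eq:total} then give $\|c\|_2^2\leq CPe^{-\sqrt K/2}$, so that $\lambda_0\|c\|_2\leq J^{-2}$. Replace $w_j$ by $w_j+u$.

After this change, every main pair outputs $0$ on the patterns of $\mathcal B$. On any other pattern, a pair with a regular index still outputs $2\xi_j$, and a pair with an irregular index outputs at least $-2\geq2\xi_j-4$. The total output of the main pairs on pattern $\mu$ is thus at least $2(1-d_\mu)$, where $d_\mu=1$ for $\mu\in\mathcal B$ and $d_\mu=D_\mu$ otherwise.

We have $d_\mu\leq\sqrt K\leq L$ and $\sum_\mu d_\mu\leq(n-1)L$. Going cyclically through the $L$ remaining pairs, we assign each pattern $\mu$ to $d_\mu$ distinct pairs, and each pair receives at most $n-1$ patterns. Almost surely, any $n$ patterns are linearly independent. So, for each pair, there is a vector $w$ orthogonal to its patterns and to no other pattern, and a vector $v$ whose inner product with each of its patterns is one. For a small enough aperture, the wedge \eqref{eq:wedge} outputs $2$ on these patterns and $0$ on all the others.

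The last unit outputs at least $-1$. The total vote on pattern $\mu$ is therefore at least $2(1-d_\mu)+2d_\mu-1=1$. This proves Theorem~\ref{thm:main}(b).\qed

\appendix

\section{Two Gaussian estimates}

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item[$\mathrm{(a)}$] Let $Z_1,\dots,Z_K$ be jointly Gaussian standard vectors such that $\Cov(Z_k,Z_l)=R_{kl}\Id$. For all square integrable functions $G_k$,
\[
\Var\sum_kG_k(Z_k)\leq\|R\|\sum_k\Var G_k(Z_k).
\]
\item[$\mathrm{(b)}$] For $|r|<1$ and $x,y\in\R$,
\[
|\varphi_r(x,y)-\varphi(x)\varphi(y)|\leq\frac{|r|}{1-|r|}\sqrt{\varphi(x)\varphi(y)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In the orthonormal Hermite basis, the variance of the sum is
\[
\sum_{\nu\neq0}\sum_{k,l}R_{kl}^{|\nu|}\,\widehat G_k(\nu)\widehat G_l(\nu).
\]
By Schur's product theorem, an entrywise product with a correlation matrix preserves the inequalities $0\preceq R\preceq\|R\|\Id$. So every entrywise power of $R$ has norm at most $\|R\|$.

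(b) Mehler's formula reads $\varphi_r(x,y)=\varphi(x)\varphi(y)\sum_{i\geq0}r^i\,\mathrm{He}_i(x)\mathrm{He}_i(y)/i!$. Bound the terms with $i\geq1$ by Cram\'er's inequality $|\mathrm{He}_i(x)|\leq1.09\sqrt{i!}\,e^{x^2/4}$; see \cite[22.14.17]{AS}.
\end{proof}

\section{Rare events}

The following is the argument of Vapnik and Chervonenkis \cite{VC}, with a large second sample. The classes to which we apply it are semi-algebraic, so no question of measurability arises.

\begin{lemma}\label{lem:rare}
Let $X_1,\dots,X_P$ be independent with law $\nu$, let $1/\delta\geq3$ be an integer, and let $\delta'\in(0,1)$. Assume that the class $\mathcal C$ has at most $\Pi$ traces on any $2P/\delta$ points. The probability that some $B\in\mathcal C$ with $\nu(B)\leq\delta$ contains at least $\delta'P$ of the $X_\mu$ is at most $2^{P+1}\Pi\,(3\delta)^{\delta'P}$.
\end{lemma}

\begin{proof}
Draw $P/\delta$ more points. Given such a set $B$, it contains at most $2P$ of the new points with probability at least $1/2$. It then contains at most $3P$ points in all. Now fix the pooled sample and order it at random. There are at most $\Pi$ traces of size at most $3P$, and at most $2^P$ sets of $\lceil\delta'P\rceil$ positions among the first $P$. A given trace fills a given set of positions with probability at most $(3\delta)^{\delta'P}$.
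\end{proof}

\section{Conditional variance of a majority}

\begin{lemma}\label{lem:majority}
For every $\eps\in(0,1/2)$ there is $T$ such that \eqref{eq:V} holds for all large $J$.
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{eq:arcsin}
\tfrac2\pi\arcsin q\leq2^q-1\qquad(0\leq q\leq1).
\end{equation}
The left-hand side is an odd power series whose coefficients are nonnegative and sum to one. It is therefore at most $cq+(1-c)q^3$, with $c=2/\pi<\log2$. The function $q^{-3}(2^q-1-cq)-(1-c)$ is convex on $(0,1]$, as its expansion shows. It vanishes at $q=1$, where its derivative is $2\log2-3+2c<0$. It is thus nonnegative, which gives \eqref{eq:arcsin}.

Let $q=r/J$. By the Berry--Esseen theorem, the sum of $r$ of the $\xi_j$ is within Kolmogorov distance $(qT)^{-1/2}$ of $\mathcal N(0,qT)$. In particular $p=\frac12+O(T^{-1/2})$. Let $X=\sum_{j\leq r}\xi_j$, and let $X',X''$ be independent copies of $\sum_{j>r}\xi_j$, independent of $X$. Then
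\[
p^2+\mathcal V(r)=\P\{X+X'\geq1,\ X+X''\geq1\}.
\]
This event is monotone in each of the three variables, so we can replace them by Gaussian variables one at a time. For $\frac12\leq q\leq1-\frac\eps2$, Sheppard's formula for the Gaussian quadrant gives
\begin{equation}\label{eq:BE}
\mathcal V(r)/p^2\leq\tfrac2\pi\arcsin q+CT^{-1/2}.
\end{equation}
With \eqref{eq:arcsin}, this proves the claim in this range when $T$ is large. For $q>1-\frac\eps2$, we use
\[
1+\mathcal V(r)/p^2\leq1/p\leq2^{1+\eps/4}\leq2^{(1+\eps)q}.
\]

It remains to treat $q<\frac12$. Hoeffding's decomposition of the symmetric function $f$ gives $\mathcal V(r)=\sum_{i\geq1}\binom ri\sigma_i^2$ for some numbers $\sigma_i$. Hence $\mathcal V(r)/r$ is nondecreasing. We apply \eqref{eq:BE} at $\lceil J/2\rceil$ and use $\frac2\pi\arcsin\frac12=\frac13$. For large $T$ and $J$,
\[
\mathcal V(r)/p^2\leq q\big(\tfrac23+CT^{-1/2}+C/J\big)\leq q\log2\leq2^q-1 .\qedhere
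\]
\end{proof}

\end{document}
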